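\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,esint}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\loc}{_{\mathrm{loc}}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\aplim}{ap\,lim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem*{Claim}{Claim}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\title[Polar sets and level sets of the gradient]{Polar sets and the Laplacian\\ on level sets of the gradient}
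\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ be a function whose Laplacian is a signed measure in an open subset of $\R^N$. By a theorem of Ambrosio, Ponce and Rodiac, the absolutely continuous part of $\Delta u$ vanishes on the level sets of $\nabla u$. We determine all Borel sets $Z$ such that the whole measure $\Delta u$ vanishes on $\{\nabla u\in Z\}$ for every $u$. In the plane they are exactly the sets of zero logarithmic capacity. In dimension $N\ge3$ only the empty set has this property, even among subharmonic functions of class $C^1$. In every dimension, if $Z$ has Hausdorff dimension less than $1$, then the restriction of $\Delta u$ to $\{\nabla u\in Z\}$ is concentrated on a set of dimension less than $N$.
\end{abstract}

\maketitle

\section{Introduction and main results}

Given an open set $\Omega\subset\R^N$, $N\ge2$, denote by $\cX(\Omega)$ the class of real functions $u\in L^1\loc(\Omega)$ whose distributional Laplacian is a locally finite signed Borel measure. Answering a question of H.~Brezis, Ambrosio, Ponce and Rodiac \cite[Theorem~1.1]{APR} showed that the absolutely continuous part of this measure satisfies
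\begin{equation}\label{eqAPR}
(\Delta u)_{\mathrm a}=0\quad\text{on }\{u=\alpha\}\cup\{\nabla u=e\}
\end{equation}
for all $\alpha\in\R$ and $e\in\R^N$. This leaves out the singular part. We consider the following question about the whole measure: For which sets $Z\subset\R^N$ does one have
\begin{equation}\label{eqQuestion}
|\Delta u|(\{\nabla u\in Z\})=0\quad\text{for every }u\in\cX(\Omega)\,?
\end{equation}

The gradient must now be defined pointwise. We say that $u$ is approximately differentiable at $x$ if there is an affine function $\ell_x$ with
\[
\aplim_{y\to x}\frac{u(y)-\ell_x(y)}{|y-x|}=0,
\]
and we then write $\nabla u(x)\coloneqq\nabla\ell_x$. This defines a Borel function on a Borel set, independently of the representative of $u$. \emph{By $\{\nabla u\in Z\}$ we always mean the set of points where this gradient exists and belongs to $Z$.} At every Lebesgue point of the distributional gradient, $\nabla u(x)$ exists and equals the Lebesgue value.

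When $\nabla u$ has bounded variation, its derivative does not charge the set of points where the Lebesgue value of $\nabla u$ lies in a given set of zero length; see \cite[Proposition~3.92]{AFP}. If only the Laplacian is a measure, the answer involves capacity instead of length and depends on the dimension. Recall that a Borel subset of $\R^2$ is \emph{polar} if it has zero logarithmic capacity.

\begin{theorem}\label{thmPolar}
Let $N=2$ and $u\in\cX(\Omega)$. For every polar Borel set $Z\subset\R^2$,
\[
|\Delta u|(\{\nabla u\in Z\})=0.
\]
\end{theorem}

Neither the assumption on $Z$ nor the one on $N$ can be weakened:

\begin{theorem}\label{thmSharp}
Let $Z\subset\R^N$ be a Borel set. Assume that $N=2$ and $Z$ is not polar, or that $N\ge3$ and $Z$ is not empty. Then there exists a subharmonic function $u\in C^1(\R^N)$ such that
\[
\Delta u(\{\nabla u\in Z\})>0.
\]
\end{theorem}

These two theorems settle question \eqref{eqQuestion}: \emph{a nonempty Borel set $Z$ satisfies \eqref{eqQuestion} if and only if $N=2$ and $Z$ is polar.} When \eqref{eqQuestion} fails and $Z$ is small, the mass that remains is still lower dimensional:

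\begin{theorem}\label{thmDimension}
For every $N\ge2$ and $0<d<1$ there exists $\epsilon=\epsilon(N,d)\in(0,1)$ with the following property. For every $u\in\cX(\Omega)$ there is a Borel set $S\subset\Omega$ with $\cH^{N-\epsilon}(S)=0$ such that
\[
|\Delta u|(\{\nabla u\in Z\}\setminus S)=0
\quad\text{for every Borel set $Z$ with }\cH^d(Z)=0.
\]
\end{theorem}

Since $S$ is Lebesgue-negligible and $\nabla u=0$ almost everywhere on $\{u=\alpha\}$, Theorem~\ref{thmDimension} strengthens \eqref{eqAPR} in every dimension.

\begin{example}
The gradient of $u(x)=x_1^2$ takes its values in a line, and $\Delta u=2\dif x$. Theorem~\ref{thmDimension} thus fails for sets $Z$ of dimension $1$. For $u(x)=|x_1|$, the measure $\Delta u$ lives on $\{x_1=0\}$, and $\nabla u$ has average zero on all balls centered there. One therefore cannot define the gradient in Theorem~\ref{thmPolar} as a limit of averages.
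\end{example}

Other proofs of \eqref{eqAPR}, or of the identity between $(\Delta u)_{\mathrm a}$ and the trace of the approximate Hessian that implies it, are due to Marano and Mosconi \cite{MM}, Raita \cite{Raita} and Verdera \cite{Verdera}. See also \cite{DKM} for nonlinear versions of the underlying estimates. These arguments differentiate $\nabla u$ at Lebesgue-almost every point, and so do not detect the singular part.

In the plane, $\nabla u$ is essentially the Cauchy transform of $\Delta u$. The closest earlier results on singular measures are those of Tolsa and Verdera \cite{TV} and of Melnikov, Poltoratski and Volberg \cite{MPV}. They prove that a nonatomic complex measure $\mu$ whose Cauchy transform vanishes $|\mu|$-almost everywhere is zero, provided that it has linear growth and finite Menger curvature \cite{TV} or, more generally, that its maximal Cauchy transform is $|\mu|$-summable \cite{MPV}. There the transform takes a single value on a set of full measure. Theorem~\ref{thmPolar} concerns real measures, but it is local, needs no summability, and allows the largest possible class of sets of values. Polar sets of values also occur in Stout's extension \cite{Stout} of Rad\'o's theorem, where the function is assumed to be holomorphic outside their preimage.

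The proof of Theorem~\ref{thmPolar} rests on a lower bound for $\int\log|\nabla w-e|\,\Delta w$ that is uniform in $e$. For Green functions and $e=0$, this integral was used by Carleson \cite{Carleson} and by Jones and Wolff \cite{JW}. We estimate it for general subharmonic functions through the total curvature of their level curves. For Theorem~\ref{thmSharp}, we repeatedly concentrate the Laplacian in small cells, so that the gradient performs a random walk. The contrast between dimensions two and three was discovered for harmonic measure by Wolff \cite{Wolff95}, and like him we obtain a favorable sign by perturbing a configuration that depends on fewer variables. Theorem~\ref{thmDimension} is in the spirit of Bourgain's theorem on harmonic measure \cite{Bourgain}. Its proof uses the principle that a measure of almost full dimension is almost uniform at most scales, familiar from entropy arguments such as \cite{HS}, and a count over patterns of scales borrowed from Cheeger and Naber \cite{CN}. We do not determine the best value of $\epsilon(N,d)$.

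Section~\ref{secLog} contains the logarithmic inequality, and Section~\ref{secReduction} a reduction to Lipschitz subharmonic functions. We combine them in Section~\ref{secPolar} to prove Theorem~\ref{thmPolar}. Sections~\ref{secWalk} and~\ref{secSharp} are devoted to Theorem~\ref{thmSharp}, and Sections~\ref{secFlat} and~\ref{secDimension} to Theorem~\ref{thmDimension}. In Section~\ref{secApplications} we return to the sets $\{u=\alpha\}$ and recover the theorems of Wolff \cite{Wolff93} and Bourgain \cite{Bourgain}.

Throughout the paper,
\[
K(x)\coloneqq\frac{1}{\sigma_N}\frac{x}{|x|^N},
\]
where $\sigma_N$ is the area of the unit sphere. For a compactly supported measure $\mu$, the field $K*\mu$ is the gradient of a function with Laplacian $\mu$.

\section{A logarithmic inequality for subharmonic functions}\label{secLog}

The topology of the plane enters through the following estimate.

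\begin{proposition}\label{propLog}
Let $D=B_r(e)\subset\R^2$ with $r\ge3$. If $g$ is smooth and subharmonic near $\overline D$, and $g(x)-|x-e|^2/2$ is constant near $\partial D$, then
\[
\int_D\log|\nabla g|\;\Delta g\dif x\ge0.
\]
\end{proposition}

\begin{proof}
For $\delta>0$, apply the divergence theorem to $\frac12\log(|\nabla g|^2+\delta)\nabla g$:
\[
\frac12\int_D\log(|\nabla g|^2+\delta)\,\Delta g
=\pi r^2\log(r^2+\delta)-\int_D\frac{D^2g[\nabla g,\nabla g]}{|\nabla g|^2+\delta}.
\]
On $D'=D\cap\{\nabla g\ne0\}$, the field $n=\nabla g/|\nabla g|$ satisfies
\[
D^2g[n,n]=\Delta g-|\nabla g|\Div n.
\]
In particular, $|\nabla g|\Div n$ is bounded. Also, $\int_{D'}\Delta g\le\int_D\Delta g=2\pi r^2$. Let $\delta\to0$, using monotone convergence on the left and dominated convergence on the right. By the coarea formula,
\begin{equation}\label{eqCoarea}
\int_D\log|\nabla g|\;\Delta g\ge2\pi r^2(\log r-1)+\int_\R\biggl(\int_{D'\cap\{g=t\}}\Div n\dif\cH^1\biggr)\dif t.
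\end{equation}

By Sard's theorem, for almost every $t$ the set $D\cap\{g=t\}$ is a finite union of disjoint smooth Jordan curves contained in $D'$. By the maximum principle, $g\le t$ in the region enclosed by any of these curves. Hence $n$ is its outer normal, $\Div n$ is its curvature, and the integral of $\Div n$ along the curve is $2\pi$. Both terms on the right of \eqref{eqCoarea} are thus nonnegative.
\end{proof}

\section{Reduction to Lipschitz subharmonic functions}\label{secReduction}

To exploit Proposition~\ref{propLog}, we have to remove the negative part of $\Delta u$ and the large values of $\nabla u$, without changing the gradient on a set of positive measure.

\begin{proposition}\label{propReduction}
Let $N=2$ and $u\in\cX(\Omega)$. Let $E$ be a Borel set of points of approximate differentiability of $u$ with $(\Delta u)^+(E)>0$. Then there exist a bounded Borel set $F\subset E$ and a locally Lipschitz subharmonic function $w$ in $\R^2$ such that
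\begin{enumerate}
\item[(i)] $\Delta w(F)>0$, and $\nabla u$ is bounded on $F$;
\item[(ii)] $w(x)-|x|^2/2$ is constant outside some disc;
\item[(iii)] for every $x\in F$, one has $w(x)=\ell_x(x)$ and $w(y)\le\ell_x(y)+o(|y-x|)$ as $y\to x$.
\end{enumerate}
\end{proposition}

We need two known facts, whose short proofs we include. The first one goes back to de la Vall\'ee Poussin and Grishin; see \cite{Sodin}. Subharmonic functions are always taken upper semicontinuous.

\begin{lemma}\label{lemContact}
If $v\le w$ are subharmonic in an open subset of $\R^2$, and $v=w>-\infty$ on a Borel set $F$, then $\Delta w(F)\ge\Delta v(F)$.
\end{lemma}

\begin{proof}
For $x\in F$ and small $r$, Jensen's formula gives
\[
\frac1{2\pi}\int_0^r\bigl(\Delta w(B_s(x))-\Delta v(B_s(x))\bigr)\frac{\dif s}s=\fint_{\partial B_r(x)}(w-v)\ge0.
\]
Thus $\Delta w(B_s(x))\ge\Delta v(B_s(x))$ for arbitrarily small $s$. The conclusion follows from the Besicovitch differentiation theorem.
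\end{proof}

The second one is a form of partial balayage; compare \cite{GS}. Given a disc $B$ and a finite measure $\lambda$ in $B$, we denote by $G\lambda$ its Green potential in $B$, so that $-\Delta G\lambda=\lambda$. We use the \emph{domination principle} \cite[Section~II.5]{ST}: if $\lambda,\nu\ge0$, $\int G\lambda\dif\lambda<\infty$ and $G\lambda\le G\nu$ holds $\lambda$-almost everywhere, then $G\lambda\le G\nu$ in $B$.

\begin{lemma}\label{lemBalayage}
Let $\sigma,\nu\ge0$ be finite measures in $B$. Assume that $\sigma$ is supported in a compact subset of $B$ on which $G\sigma$ and $G\nu$ are bounded. Then there exists a measure $0\le\lambda\le\sigma$ such that
\[
\lambda(B)\le\nu(B),\qquad G\lambda\le G\nu\ \text{ in }B,\qquad G\lambda=G\nu\quad(\sigma-\lambda)\text{-a.e.}
\]
\end{lemma}

\begin{proof}
The operator $g\mapsto G(g\sigma)$ is bounded in $L^2(\sigma)$ by Schur's test, and it is symmetric and nonnegative. The convex continuous functional
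\[
g\longmapsto\int\Bigl(\frac12G(g\sigma)-G\nu\Bigr)g\dif\sigma
\]
therefore has a minimizer $g$ in $\{0\le g\le1\}$. Put $\lambda=g\sigma$. By minimality, up to $\sigma$-negligible sets, $G\lambda\le G\nu$ on $\{g>0\}$ and $G\lambda\ge G\nu$ on $\{g<1\}$. The domination principle gives the last two assertions.

Let $\omega$ be the capacitary measure of a closed disc in $B$ that contains $\supp\sigma$. Then $G\omega\le1$, with equality on that disc, and so
\[
\lambda(B)=\int G\omega\dif\lambda=\int G\lambda\dif\omega\le\int G\nu\dif\omega=\int G\omega\dif\nu\le\nu(B).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propReduction}]
Write $\mu=\Delta u$. After removing a $\mu^+$-negligible set from $E$, we have $\mu^-(B_r(x))=o(\mu^+(B_r(x)))$ as $r\to0$, for every $x\in E$. A small disc $B\Subset\Omega$ centered at a $\mu^+$-density point of $E$ satisfies
\[
\mu^+(E\cap B)>\mu^-(B).
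\]
We restrict $\mu$ to $B$. By Weyl's lemma, $u=h-G\mu^++G\mu^-$ almost everywhere in $B$, with $h$ harmonic.

\begin{Claim}
For every $x\in E\cap B$, we have $G|\mu|(x)<\infty$ and
\[
\ell_x(x)=h(x)-G\mu^+(x)+G\mu^-(x).
\]
\end{Claim}

\begin{proof}[Proof of the Claim]
Since $\nabla u-K*\mu$ is smooth in $B$, we have $\int_{B_r(x)}|\nabla u|=O(r)$. By Poincar\'e's inequality, the mean oscillation of $u$ on $B_r(x)$ stays bounded as $r\to0$. As $u$ has a finite approximate limit at $x$, its averages on $B_r(x)$ also stay bounded.

The average of $u$ on $\partial B_r(x)$ has derivative $\mu(B_r(x))/2\pi r$, which is at least $|\mu|(B_r(x))/4\pi r$ for small $r$. The last function must be summable near $r=0$, for otherwise the averages of $u$ would tend to $-\infty$. This means that $G|\mu|(x)<\infty$. The identity follows since a point where a superharmonic function is finite is a Lebesgue point, with the same value.
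\end{proof}

We first remove $\mu^-$. Take a compact set $F_0\subset E\cap B$ on which $G|\mu|$ is bounded and such that $\mu^+(F_0)>\mu^-(B)$. Let $\lambda$ be given by Lemma~\ref{lemBalayage} with $\sigma=\mu^+\lfloor_{F_0}$ and $\nu=\mu^-$. The function
\[
v\coloneqq h-G(\mu^+-\lambda)
\]
is subharmonic in $B$ and bounded from below on $F_0$, and $v\le u$ almost everywhere. The set $F_1\coloneqq F_0\cap\{G\lambda=G\mu^-\}$ satisfies
\[
\Delta v(F_1)=(\sigma-\lambda)(F_0)\ge\mu^+(F_0)-\mu^-(B)>0.
\]
We show that, for every $x\in F_1$,
\begin{equation}\label{eqTouch}
v(x)=\ell_x(x)\quad\text{and}\quad v(y)\le\ell_x(y)+o(|y-x|).
\end{equation}
The equality comes from the Claim. Let $m(r)=\sup_{B_r(x)}(v-\ell_x)^+$, which is finite for small $r$. Given $\eta>0$, for small $r$ the set $\{v-\ell_x>\eta r\}$ occupies at most $1/16$ of $B_{2r}(x)$, because $v\le u$. By the submean inequality,
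\[
m(r)\le4\fint_{B_{2r}(x)}(v-\ell_x)^+\le4\eta r+\frac14m(2r).
\]
Iteration gives $\limsup_{r\to0}m(r)/r\le8\eta$, whence \eqref{eqTouch}.

We next extend $v$ to the plane. Write $B=B_{r_0}(x_0)$ and take $r_1<r_2<r_0$ with $F_0\subset B_{r_1}(x_0)$. For large $A$, the cone $c(x)=A(|x-x_0|-r_1)$ satisfies $c<v$ on $F_0$ and $c>v$ near $\partial B_{r_2}(x_0)$. Define $v_1=\max\{v,c\}$ in $B_{r_2}(x_0)$ and $v_1=c$ elsewhere. Then $v_1$ is subharmonic in $\R^2$, $v_1(x)-A|x|$ is bounded from above, and $v_1$ satisfies \eqref{eqTouch} on $F_1$. Hence, for $M\ge A$ large enough, the Borel set $F$ of points $x\in F_1$ such that
\[
|\nabla u(x)|\le M\quad\text{and}\quad v_1(y)\le v_1(x)+M|y-x|\ \text{ for every }y\in\R^2
\]
has $\Delta v(F)>0$.

Finally, consider the sup-convolution
\[
v_2(z)\coloneqq\sup_{y\in\R^2}\bigl(v_1(y)-2M|y-z|\bigr).
\]
It is finite and Lipschitz, and $v_2\ge v_1$. It is subharmonic, being a continuous supremum of the subharmonic functions $v_1(\cdot+\xi)-2M|\xi|$.

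Let $x\in F$ and $0<\eta\le M$. Take $\delta>0$ such that $v_1(y)\le\ell_x(y)+\eta|y-x|$ in $B_\delta(x)$, and let $|z-x|<\delta/3$. If $|y-x|<\delta$, then
\[
v_1(y)-2M|y-z|\le\ell_x(z)+\eta|z-x|.
\]
If $|y-x|\ge\delta$, then
\[
v_1(y)-2M|y-z|\le\ell_x(x)-M|y-x|+2M|z-x|\le\ell_x(x)-M|z-x|\le\ell_x(z).
\]
Thus $v_2$ satisfies (iii). In particular $v_2=v$ on $F$, and Lemma~\ref{lemContact} in $B_{r_2}(x_0)$ gives $\Delta v_2(F)>0$. We take $w(x)=\max\{v_2(x),|x|^2/2-C\}$, with $C$ so large that $w=v_2$ in $B$.
\end{proof}

\section{Proof of Theorem~\ref{thmPolar}}\label{secPolar}

Let $Z$ be a Borel set with $|\Delta u|(\{\nabla u\in Z\})>0$. We show that $Z$ is not polar. Replacing $(u,Z)$ by $(-u,-Z)$ if necessary, we may apply Proposition~\ref{propReduction} to $E=\{\nabla u\in Z\}$.

Let $w_\delta=\varrho_\delta*w$ for $0<\delta<1$, where $\varrho_\delta$ is a standard radial mollifier supported in $B_\delta$. Fix $R\ge2$ such that $F\subset B_{R-1}$, $|\nabla u|\le R$ on $F$, and each $w_\delta(x)-|x|^2/2$ is constant outside $B_{R-1}$. Let $L$ be the sum of $R$ and the Lipschitz constant of $w$ in $B_{3R+1}$.

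Given $|e|\le R$, we apply Proposition~\ref{propLog} to $g(x)=w_\delta(x)-e\cdot x$ in $D=B_{2R}(e)$. Since $B_R\subset D$ and $|\nabla g|\le L$ in $D$,
\[
\int_{B_R}\log\frac L{|\nabla w_\delta-e|}\;\Delta w_\delta
\le\int_D\log\frac L{|\nabla g|}\;\Delta g\le8\pi R^2\log L.
\]
As $\Delta w_\delta=\varrho_\delta*\Delta w$ and the integrand is nonnegative, Tonelli's theorem yields
\begin{equation}\label{eqMollified}
\int_F\biggl(\int\varrho_\delta(y-x)\log\frac L{|\nabla w_\delta(y)-e|}\dif y\biggr)\dif(\Delta w)(x)\le8\pi R^2\log L.
\end{equation}

For $x\in F$, the averages of $w-\ell_x$ on discs centered at $x$ are nonnegative. By (iii) we then have $\fint_{B_r(x)}|w-\ell_x|=o(r)$, and so
\[
\sup_{B_\delta(x)}|\nabla w_\delta-\nabla u(x)|\le\frac C\delta\fint_{B_{2\delta}(x)}|w-\ell_x|\to0\quad\text{as }\delta\to0.
\]
Let $m$ be the image of $\Delta w\lfloor_F$ under $\nabla u$. Fatou's lemma in \eqref{eqMollified} gives
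\[
\int\log\frac L{|z-e|}\dif m(z)\le8\pi R^2\log L\quad\text{for every }e\in\overline B_R.
\]
Thus $m$ is a nonzero measure with finite logarithmic energy, concentrated on $Z\cap\overline B_R$. Such a measure vanishes on polar Borel sets \cite[Theorem~3.2.3]{Ransford}. Hence $Z$ is not polar.\qed

\section{Moving the gradient by concentration of mass}\label{secWalk}

We call \emph{profile} a bounded probability density $\phi$ that vanishes outside $B_1$. Its field $Y\coloneqq K*\phi$ is bounded and continuous. Since $K$ is odd,
\begin{equation}\label{eqMean}
\int Y\phi=0.
\end{equation}
If the Laplacian in a small cell is replaced by a concentrated copy of $\phi$, the gradient on that copy changes by a multiple of $Y$. The next proposition gives a condition under which such steps lead the gradient to a prescribed set.

\begin{proposition}\label{propWalk}
Let $\phi$ be a profile and $\kappa>0$. Let $T:\R^N\to[0,\infty)$ be continuous with $T(0)=0$, and put $Z_0=\{T=0\}$. Assume that, whenever $|e|\le2$ and $0\le s\le\kappa\dist(e,Z_0)$, there exists a rotation $O$ such that
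\begin{equation}\label{eqDrift}
\int T(e+sOY(y))\,\phi(y)\dif y\le T(e)-s^2.
\end{equation}
Then there exists a subharmonic function $u\in C^1(\R^N)$ with $|\nabla u|\le2$ and $\Delta u(\{\nabla u\in Z_0\})>0$.
\end{proposition}

Put $b=\|Y\|_\infty$ and fix a half-open cube $Q_0$. A pair $(f,g)$ of bounded measurable functions that vanish outside $Q_0$ is \emph{admissible} if $0\le g\le f$ and $\int f=1$. The field $K*f$ is then bounded and uniformly continuous. Here $f$ will be the Laplacian, and $g$ the part of it that we follow.

\begin{lemma}\label{lemStage}
Under the assumptions of Proposition~\ref{propWalk}, let $(f_0,g_0)$ be admissible, $V_0=K*f_0$, and let $\delta,\tau>0$ satisfy
\[
\|V_0\|_\infty+\delta\le2\quad\text{and}\quad\int T(V_0)g_0<\tau.
\]
For every $\tau'>0$, there exists an admissible pair $(f_1,g_1)$ such that $V_1=K*f_1$ satisfies
\[
\|V_1-V_0\|_\infty<\delta,\qquad\int T(V_1)g_1<\tau',\qquad\int g_1\ge\int g_0-\frac{9b^2\tau}{\delta^2}.
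\]
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the class of admissible pairs $(f,g)$ such that $\int g=\int g_0$ and $V=K*f$ satisfies $\|V-V_0\|_\infty<\delta$. For such a pair, define
\[
J(f,g)=\int\Psi(x,V(x))g(x)\dif x,\quad\text{where }\Psi(x,e)=T(e)+\frac{|e-V_0(x)|^2}{2b^2},
\]
and
\[
s(x)=\min\Bigl\{\kappa\dist(V(x),Z_0),\ \frac{\delta-|V(x)-V_0(x)|}{2b}\Bigr\}.
\]
Note that $0\le\inf_{\mathcal A}J\le J(f_0,g_0)<\tau$.

\begin{Claim}
For every $(f,g)\in\mathcal A$, we have $\inf_{\mathcal A}J\le J(f,g)-\frac12\int s^2g$.
\end{Claim}

\begin{proof}[Proof of the Claim]
Divide $Q_0$ into half-open cubes $Q$ of side $h$ and center $x_Q$. The constants below may depend on $(f,g)$ but not on $h$. Put $m_Q=\int_Qg\le Ch^N$ and $s_Q=s(x_Q)$. Let $O_Q$ be a rotation for which \eqref{eqDrift} holds with $e=V(x_Q)$ and $s=s_Q$.

Call $Q$ \emph{active} if $m_Q>0$ and $s_Q\ge\sqrt h$. In this case define $r_Q$ by $m_Qr_Q^{1-N}=s_Q$. Then $r_Q^{N-1}\le Ch^{N-1/2}$, so that $r_Q\le h/4$ for small $h$. With $y_Q(x)=O_Q^{-1}(x-x_Q)/r_Q$, the function $\phi_Q=m_Qr_Q^{-N}\phi\circ y_Q$ has mass $m_Q$, vanishes outside $B_{h/4}(x_Q)$, and satisfies
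\[
K*\phi_Q=s_Q\,O_QY\circ y_Q.
\]
Let $g^h=\phi_Q$ on each active cube and $g^h=g$ elsewhere, and let $f^h=f-g+g^h$. The pair $(f^h,g^h)$ is admissible.

For an active cube $Q$, we have $|K*(g\chi_Q)|\le Ch$ everywhere and $|K*\phi_Q|\le Ch$ outside $Q$. Since the two masses are equal,
\[
|K*(\phi_Q-g\chi_Q)(x)|\le\frac{Ch^{N+1}}{|x-x_Q|^N}\quad\text{if }|x-x_Q|\ge Nh.
\]
Summing over the cubes, we find that $V^h=K*f^h$ satisfies, uniformly in $\R^N$,
\begin{equation}\label{eqStep}
V^h=V+\sum_{Q\text{ active}}\chi_Q\,s_Q\,O_QY\circ y_Q+O\bigl(h\log(1/h)\bigr).
\end{equation}
Thus $|V^h-V_0|\le|V-V_0|+bs+o(1)\le\frac12(\delta+\|V-V_0\|_\infty)+o(1)$, and $(f^h,g^h)\in\mathcal A$ for small $h$.

On an active cube, \eqref{eqStep} and uniform continuity, followed by \eqref{eqDrift} and \eqref{eqMean}, give
\begin{align*}
\int_Q\Psi(x,V^h)g^h&=m_Q\Bigl(\int\Psi\bigl(x_Q,V(x_Q)+s_QO_QY\bigr)\phi+o(1)\Bigr)\\
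&\le m_Q\Bigl(\Psi(x_Q,V(x_Q))-\frac12s_Q^2+o(1)\Bigr),
\end{align*}
uniformly in $Q$. The final bound also holds on the other cubes, where $m_Q=0$ or $s_Q^2<h$. It remains to sum over $Q$ and let $h\to0$.
\end{proof}

Take $0<\eta\le\delta/4b$ such that $T(e)<\tau'$ whenever $|e|\le2$ and $\kappa\dist(e,Z_0)<\eta$. By the Claim, $\int s^2g$ tends to zero along a minimizing sequence of $J$. We can thus choose $(f,g)\in\mathcal A$ with $J(f,g)<\tau$ and $\int s^2g\le\eta^2b^2\tau/\delta^2$. On the set
\[
X=\{s<\eta\}\cap\{|V-V_0|\le\delta/2\},
\]
the minimum that defines $s$ is attained by its first term, so $T(V)<\tau'$. By Chebyshev's inequality,
\[
\int_{\R^N\setminus X}g\le\frac1{\eta^2}\int s^2g+\frac{8b^2}{\delta^2}J(f,g)\le\frac{9b^2\tau}{\delta^2}.
\]
The pair $(f_1,g_1)=(f,g\chi_X)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propWalk}]
For $j\ge1$, let $\delta_j=2^{-j}$ and $\tau_j=8^{-j}/(18b^2)$. Let $f_1=g_1=\chi_{Q_0}/|Q_0|$, where $Q_0$ is so large that $V_1=K*f_1$ satisfies $|V_1|\le1$ and $T(V_1)<\tau_1$. Lemma~\ref{lemStage} gives inductively admissible pairs $(f_j,g_j)$ whose fields $V_j=K*f_j$ satisfy
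\[
\|V_{j+1}-V_j\|_\infty<2^{-j},\qquad\int T(V_j)g_j<\tau_j,\qquad\int g_{j+1}\ge\int g_j-2^{-j-1}.
\]
The fields $V_j$ are gradients, so they converge uniformly to $\nabla u$ for some $u\in C^1(\R^N)$ with $|\nabla u|\le2$. A subsequence of $g_j\dif x$ converges weakly to a measure $\lambda\ge0$ on $\overline{Q_0}$ of mass at least $1/2$. Since $\Div V_j=f_j\ge g_j$, we have $\Delta u\ge\lambda$. Finally, $\int T(\nabla u)\dif\lambda=0$ by uniform convergence, so $\lambda$ is concentrated on $\{\nabla u\in Z_0\}$.
\end{proof}

\section{Proof of Theorem~\ref{thmSharp}}\label{secSharp}

In dimension three we use a profile whose field has more than half of its variance in one direction.

\begin{lemma}\label{lemProfile}
There exists a profile $\phi$ in $\R^3$ such that $\int|Y|^2\phi<2\int(Y\cdot e_3)^2\phi$.
\end{lemma}

\begin{proof}
Let $q(\xi)=\xi_1^2+\xi_2^2-\xi_3^2$. By scaling, it suffices to find a bounded, compactly supported $\phi\ge0$ with $\int q(K*\phi)\phi<0$. For a smooth function $v$, with subscripts denoting derivatives,
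\[
v_i^2v_{ii}=\partial_i(v_i^3/3)\quad\text{and}\quad v_i^2v_{jj}-v_j^2v_{ii}=\partial_j(v_i^2v_j)-\partial_i(v_j^2v_i).
\]
Hence there is a polynomial vector field $\Theta$ such that
\begin{equation}\label{eqNull}
q(\nabla v)\Delta v=2v_1^2v_{22}+\Div\Theta(\nabla v).
\end{equation}

Let $\zeta\ge0$ be a smooth radial function of $(x_2,x_3)$ that is positive precisely in the open unit disc. Let $W(x_2,x_3)$ be its radial logarithmic potential, with $\Delta W=\zeta$. At $(x_2,x_3)=(r,0)$ we have $W_{22}=\zeta-W_2/r$, which is negative for $r<1$ close to $1$. We regard $W$ and $\zeta$ as functions in $\R^3$. Take a nonzero smooth $\psi$ with compact support in
\[
\{0<x_1<1\}\cap\{\zeta>0\}\cap\{W_{22}<0\},
\]
so small in $C^2$ that $v=W+\psi$ satisfies $\Delta v\ge0$ everywhere and $v_{22}<0$ on $\supp\psi$. By radial symmetry, $q(\nabla W)\Delta W$ has integral zero on $\{0<x_1<1\}$. Applying \eqref{eqNull} to $v$ and to $W$, we get
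\[
I\coloneqq\int_{\{0<x_1<1\}}q(\nabla v)\Delta v=2\int\psi_1^2v_{22}<0.
\]

Extend $v$ from this slab periodically in $x_1$, and let $\phi^n=\chi_{\{0<x_1<n\}}\Delta v$ for integers $n\ge2$. The convolution $K*\zeta$ converges absolutely in $\R^3$ and equals $\nabla W$, while $K*\Delta\psi=\nabla\psi$. Thus, for $0<x_1<n$,
\[
|K*\phi^n(x)-\nabla v(x)|\le\int_{\{y_1\notin(0,n)\}}|K(x-y)|\zeta(y)\dif y\le\frac C{1+\min\{x_1,n-x_1\}}.
\]
Therefore $\int q(K*\phi^n)\phi^n=nI+O(\log n)$, which is negative for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmSharp}]
Adding a linear function to $u$, we may translate $Z$ freely.

Assume first that $N=2$. By Ancona's theorem \cite{Ancona}, every nonpolar compact set contains a nonempty compact set that is not thin at any of its points. Take such a set $Z_1\subset Z$, with $0\in Z_1$, and take $R>2$ with $Z_1\subset B_R$. The open set $U=B_R\setminus Z_1$ is regular for the Dirichlet problem. Let $H\in C(\overline U)$ be harmonic in $U$ with $H(e)=|e|^2$ on $\partial U$. Define
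\[
T(e)=8\pi^2\bigl(H(e)-|e|^2\bigr)\ \text{ in }U,\qquad T=0\ \text{ in }\R^2\setminus U.
\]
This function is continuous, and it is positive in $U$. For $\phi=\chi_{B_1}/\pi$ we have $Y(y)=y/2\pi$ in $B_1$, and $\int|Y|^2\phi=1/(8\pi^2)$. By the mean value property of $H$, \eqref{eqDrift} holds with equality for $\kappa=1$. Since $Z_0\cap\overline B_2\subset Z_1$, Proposition~\ref{propWalk} gives the conclusion.

Assume now that $N=3$ and $0\in Z$. Take $\phi$ from Lemma~\ref{lemProfile}, and $0<\gamma<1$ so small that
\[
\int\bigl(|Y|^2-(2-\gamma)(Y\cdot e_3)^2\bigr)\phi<0.
\]
By Taylor's formula and \eqref{eqMean}, there exist $c,\kappa>0$ such that
\[
\int|e_3+tY|^\gamma\phi\le1-ct^2\quad\text{for }0\le t\le\kappa.
\]
Given $0<|e|\le2$, let $O$ be a rotation with $Oe_3=e/|e|$. For $0\le s\le\kappa|e|$,
\[
\int|e+sOY|^\gamma\phi\le|e|^\gamma-cs^2|e|^{\gamma-2}\le|e|^\gamma-\frac c4s^2.
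\]
Proposition~\ref{propWalk} thus applies with $T(e)=4|e|^\gamma/c$ and $Z_0=\{0\}$.

For $N>3$, we regard the function obtained for $N=3$ as a function of $N$ variables.
\end{proof}

\section{Poisson extensions of measures of large dimension}\label{secFlat}

Let $P_s$ be the Poisson kernel of the half-space $\R^N\times(0,\infty)$, and write $P\lambda(x,s)=P_s*\lambda(x)$. We denote by $D$ the derivative in all $N+1$ variables. In this section and the next, $C$ and $c$ are positive constants that depend only on $N$. Constants $C'$ may also depend on the measures and on the fixed parameters.

Given a probability measure $\sigma$, put $\rho=P\sigma$ and
\[
\beta(x,s)^2\coloneqq s^{1-N}\int_{B_{2s}(x)\times(s/2,2s)}|D\log\rho|^2.
\]
By Harnack's inequality, $\beta\le C$. This quantity measures how far $\sigma$ is from being uniform near $x$ at scale $s$.

\begin{proposition}\label{propEntropy}
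Let $0<\epsilon<1$. If $\sigma$ is supported in $\overline B_1$ and $\sigma(B_r(x))\le C'r^{N-\epsilon}$ for all $x$ and $r$, then
\[
\limsup_{r\to0}\frac1{\log(1/r)}\int_r^1\beta(x,s)^2\frac{\dif s}s\le C\epsilon\quad\text{for $\sigma$-almost every }x.
\]
\end{proposition}

\begin{proof}
The growth condition gives $\rho(\cdot,s)\le C's^{-\epsilon}$. Given a Borel set $A$ with $m\coloneqq\sigma(A)>0$, put
\[
\rho_A=P(\sigma\lfloor_A),\qquad\Phi=\rho_A\log\frac{\rho_A^2}\rho,\qquad H(s)=\int_{\R^N}\Phi(y,s)\dif y.
\]
Since $\rho$ and $\rho_A$ are harmonic,
\[
\Delta_{y,s}\Phi=\rho_A\bigl(|D\log\rho_A|^2+|D\log\rho_A-D\log\rho|^2\bigr)\ge\frac12\rho_A|D\log\rho|^2.
\]
As $|y|\to\infty$, $\Phi$ and its derivatives are $O(|y|^{-N-1}\log|y|)$, locally uniformly in $s$. Integration in $y$ thus gives
\[
H''(s)\ge\frac12\int_{\R^N}\rho_A|D\log\rho|^2\dif y.
\]
From $\rho_A\le\rho$ we get $H(s)\le m\log(C's^{-\epsilon})$. Both $\rho(\cdot,1)$ and $\rho_A(\cdot,1)/m$ are comparable to $P_1$, so $H(1)\ge m(2\log m-C)$. By convexity, $H'(1)\le H(2)-H(1)$. For $0<r<1/8$ we deduce that
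\[
\int_r^1(s-r)H''(s)\dif s=H(r)-H(1)+(1-r)H'(1)\le m\Bigl(\epsilon\log\frac1r+4\log\frac1m+C'\Bigr).
\]
Since $s^{-N}\sigma(A\cap B_{4s}(y))\le C\rho_A(y,s)$, Fubini's theorem now yields
\begin{align*}
\int_A\int_{4r}^{1/2}\beta(x,s)^2\frac{\dif s}s\dif\sigma(x)
&\le C\int_{2r}^1\int_{\R^N}s\,\rho_A|D\log\rho|^2\dif y\dif s\\
&\le C_1m\Bigl(\epsilon\log\frac1r+4\log\frac1m+C'\Bigr),
\end{align*}
with $C_1=C_1(N)$. Take for $A$ the set where the inner integral on the left exceeds $2C_1\epsilon\log(1/r)$. We get $\sigma(A)\le C'r^{\epsilon/4}$. The conclusion follows from the Borel--Cantelli lemma along $r=2^{-j}$ and the boundedness of $\beta$.
\end{proof}

\section{Proof of Theorem~\ref{thmDimension}}\label{secDimension}

Write $\mu=\Delta u$. An integer $\Lambda\ge8$ and a number $\epsilon\in(0,1)$, depending only on $N$ and $d$, are fixed in \eqref{eqChoice} below. The set
\[
S\coloneqq\Bigl\{x\in\Omega:\limsup_{r\to0}r^{\epsilon-N}|\mu|(B_r(x))=\infty\Bigr\}
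\]
satisfies $\cH^{N-\epsilon}(S)=0$; see \cite[Theorem~2.56]{AFP}.

The assertion for this set $S$ is local. After multiplication by a cutoff function and a translation, we may assume that $u\in\cX(\R^N)$ has compact support in $B_1$. Its distributional gradient is then $V\coloneqq K*\mu$. At $x\notin S$ this convolution converges absolutely. Such a point is a Lebesgue point of $V$ with value $V(x)$, by dominated convergence (see \cite[Section~6]{APR}). Thus $\nabla u(x)=V(x)$ for $x\notin S$.

Suppose that $\cH^d(Z)=0$ and $|\mu|(\{V\in Z\}\setminus S)>0$. Multiplying $u$ and $Z$ by a nonzero constant, we find a Borel set $F\subset\{V\in Z\}\setminus S$ such that $\sigma\coloneqq\mu\lfloor_F$ is a probability measure as in Proposition~\ref{propEntropy}. The measure $\nu=\mu-\sigma$ is singular with respect to $\sigma$. Put $\rho=P\sigma$, $p=P\mu$ and
\[
a(x,s)\coloneqq\frac1{\rho(x,s)}\biggl(s|D\rho(x,s)|+|(p-\rho)(x,s)|+\sum_{i=1}^3s^i\sup_{|y-x|\le s}|D^ip(y,s)|\biggr).
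\]
Interior estimates for harmonic functions and Harnack's inequality give
\[
a\le C\bigl(\beta+P|\nu|/\rho\bigr).
\]

By the Besicovitch differentiation theorem, $\sigma$-almost every $x$ satisfies $|\nu|(B_r(x))=o(\sigma(B_r(x)))$ and $\liminf_{r\to0}r^{-N}\sigma(B_r(x))>0$. As $P_s$ is radially decreasing, at such a point $\inf_{0<s\le1}\rho(x,s)>0$ and $P|\nu|(x,s)=o(\rho(x,s))$ as $s\to0$. We combine this with Proposition~\ref{propEntropy} and the Cauchy--Schwarz inequality. We obtain $c_0,r_0>0$ and a Borel set $F_0\subset F\cap B_1$ with $\sigma(F_0)>0$ such that, for every $x\in F_0$,
\begin{equation}\label{eqAverage}
\inf_{0<s\le1}\rho(x,s)\ge c_0\quad\text{and}\quad\int_r^1a(x,s)\frac{\dif s}s\le\theta\log\frac1r\ \text{ for }r\le r_0.
\end{equation}
Here $\theta=C\sqrt\epsilon$, and \eqref{eqChoice} will ensure that $2\theta\le1/\Lambda$.

Let $t_k=\Lambda^{-k}$. We say that an integer $k\ge1$ is \emph{flat} for $x$ if
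\begin{equation}\label{eqFlat}
\int_{\{0<s<1,\ |\log(s/t_k)|<b\}}a(x,s)\frac{\dif s}s\le\frac b\Lambda\quad\text{for every }b\ge1.
\end{equation}

\begin{claim}\label{claimCount}
If $x\in F_0$ and $t_n\le r_0$, then at most $4\theta n\Lambda\log\Lambda$ integers $1\le k\le n$ are not flat for $x$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claimCount}]
We work in the variable $\log(1/s)$. Put $\tau_k=k\log\Lambda$. For $b\ge\tau_n$, the integral in \eqref{eqFlat} is at most $2\theta b\le b/\Lambda$, by \eqref{eqAverage}. If $k\le n$ is not flat, then \eqref{eqFlat} therefore fails for some $1\le b_k<\tau_n$. From the intervals $(\tau_k-b_k,\tau_k+b_k)$, extract a subfamily with the same union that covers each point at most twice. By \eqref{eqAverage}, this union has length at most
\[
4\Lambda\int_{t_n^2}^1a(x,s)\frac{\dif s}s\le8\theta\Lambda\tau_n.
\]
It contains the disjoint intervals $(\tau_k-1,\tau_k+1)$ for all $k\le n$ that are not flat.
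\end{proof}

At a flat scale, $V$ is close to a nonconstant affine map. This confines its approximate level sets to a slab. Fix $k_0\ge1$ with $t_{k_0}|\mu|(\R^N)\le c_0/\Lambda$.

\begin{claim}\label{claimSlab}
Let $k\ge k_0$ be flat for $x\in F_0$. There exists a hyperplane $\Pi$ such that $\dist(y,\Pi)\le Ct_{k+1}$ whenever $y\in F_0$, $k$ is flat for $y$,
\[
|y-x|\le t_k\quad\text{and}\quad|V(y)-V(x)|\le c_0t_{k+1}.
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{claimSlab}]
Write $t=t_k$ and $\bar\rho=\rho(x,t)\ge c_0$. Let $z$ be $x$ or $y$. By Harnack's inequality, $\rho(z,t)\le C\bar\rho$. Since $s|\partial_s\log\rho|\le a$, flatness implies that $\rho(z,s)\le C\e^{b/\Lambda}\bar\rho$ in the domain of integration of \eqref{eqFlat}. Splitting according to the integer part of $|\log(s/t)|$, we get
\begin{equation}\label{eqTails}
\int_0^1\min\Bigl\{\frac st,\frac ts\Bigr\}(a\rho)(z,s)\frac{\dif s}s
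\le C\bar\rho\sum_{b=1}^\infty\e^{1-b+b/\Lambda}\frac b\Lambda\le\frac{C\bar\rho}\Lambda.
\end{equation}

A direct computation shows that $K=-\int_0^\infty s\nabla P_s\dif s$ and $|K|=\int_0^\infty s|\nabla P_s|\dif s$. Hence $V(z)=-\int_0^\infty s\nabla p(z,s)\dif s$, where $\nabla$ acts on the first $N$ variables. By \eqref{eqFlat} with $b=1$, there exists $t'\in(t,\e t)$ with $a(x,t')\le1/\Lambda$. Consider the smooth field
\[
W\coloneqq-\int_{t'}^\infty s\nabla p(\cdot,s)\dif s.
\]
By \eqref{eqTails} and the choice of $k_0$,
\begin{gather*}
|V(z)-W(z)|\le\int_0^{t'}(a\rho)(z,s)\dif s\le\frac{Ct\bar\rho}\Lambda,\\
\sup_{B_t(x)}|\nabla^2W|\le\int_t^1(a\rho)(x,s)\frac{\dif s}{s^2}+C|\mu|(\R^N)\le\frac{C\bar\rho}{t\Lambda}.
\end{gather*}
On the other hand, since $p$ is harmonic,
\[
\Div W(x)=\int_{t'}^\infty s\,\partial_s^2p(x,s)\dif s=(p-t'\partial_sp)(x,t')\ge\Bigl(1-\frac1\Lambda\Bigr)\rho(x,t')\ge c\bar\rho.
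\]
Some component of $W$ thus has a gradient $\xi$ at $x$ with $|\xi|\ge c\bar\rho/N$. This vector does not depend on $y$. By Taylor's formula,
\[
|\xi\cdot(y-x)|\le|V(y)-V(x)|+\frac{Ct\bar\rho}\Lambda\le C\bar\rho\,t_{k+1}.
\]
We take $\Pi=x+\xi^\perp$.
\end{proof}

Let $n>k_0$ with $t_n\le r_0$, and let $U\subset\R^N$ be a Borel set with $\diam U\le c_0t_n$. We estimate the measure of $F_0\cap\{V\in U\}$. Split this set into at most $2^n$ classes, according to which integers $k_0\le k<n$ are flat.

Consider nested grids of half-open cubes, where those of generation $k$ have diameter $t_k$. Each cube has $\Lambda^N$ children. If $k$ is flat for a given class, then by Claim~\ref{claimSlab} this class meets at most $C_2\Lambda^{N-1}$ children of any cube of generation $k$, where $C_2=C_2(N)\ge1$. By Claim~\ref{claimCount}, each class thus meets at most
\[
C'C_2^n\,\Lambda^{(N-1)n+4\theta n\Lambda\log\Lambda}
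\]
cubes of generation $n$. Each of them has $\sigma$-measure at most $C'\Lambda^{-(N-\epsilon)n}$.

We choose first $\Lambda$ and then $\epsilon$ so that
\begin{equation}\label{eqChoice}
2C_2\le\Lambda^{(1-d)/2}\quad\text{and}\quad\epsilon+4\theta\Lambda\log\Lambda\le\frac{1-d}2.
\end{equation}
Then $\sigma(F_0\cap\{V\in U\})\le C't_n^d$, with $C'$ independent of $n$ and $U$. Consequently,
\[
\sigma(F_0\cap\{V\in U\})\le C'(\diam U)^d
\]
for every Borel set $U$ of small diameter. As $\cH^d(Z)=0$ and $V(F_0)\subset Z$, we get $\sigma(F_0)=0$, which is a contradiction.\qed

\section{Two applications}\label{secApplications}

\subsection{Level sets of the function}
We denote by $\{u=\alpha\}$ the set of Lebesgue points of $u$ with value $\alpha$. The example $u(x)=|x_1|$ shows that $\Delta u$ may charge this set. The size of that part of the measure is controlled as follows.

\begin{corollary}\label{corLevel}
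Let $u\in\cX(\Omega)$ and $\alpha\in\R$. The restriction of $\Delta u$ to $\{u=\alpha\}$ is concentrated on a set of $\sigma$-finite length if $N=2$, and on a set of Hausdorff dimension at most $N-\epsilon(N,1/2)$ if $N\ge3$.
\end{corollary}

\begin{proof}
Locally, $u-\alpha=u_1-u_2$ with $u_1$ and $u_2$ subharmonic. Then $(u-\alpha)^+=\max\{u_1,u_2\}-u_2$, so both functions $(u-\alpha)^\pm$ belong to $\cX(\Omega)$. They have Lebesgue value $0$ on $\{u=\alpha\}$. It thus suffices to treat the case $u\ge0$ and $\alpha=0$.

The set $\Sigma$ where $\limsup_{r\to0}r^{1-N}|\Delta u|(B_r(x))>0$ is $\sigma$-finite for $\cH^{N-1}$. Let $x\in\{u=0\}\setminus\Sigma$. The average of $u$ on $\partial B_r(x)$ has derivative $\Delta u(B_r(x))/\sigma_Nr^{N-1}=o(1)$. It therefore has a limit as $r\to0$, which must be $0$, and it is $o(r)$. Since $u\ge0$, we get $\fint_{B_r(x)}|u|=o(r)$, whence $\nabla u(x)=0$. We conclude by Theorems~\ref{thmPolar} and~\ref{thmDimension} with $Z=\{0\}$.
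\end{proof}

\subsection{Harmonic measure}
Let $U\subset\R^N$ be a bounded domain and let $u$ be its Green function with pole $x_0$, extended by zero. In $\R^N\setminus\{x_0\}$, the measure $\Delta u$ is the harmonic measure $\omega^{x_0}$. The regular boundary points carry $\omega^{x_0}$ and belong to $\{u=0\}$. Corollary~\ref{corLevel} thus gives another proof of Wolff's theorem \cite{Wolff93} that planar harmonic measure is concentrated on a set of $\sigma$-finite length. This proof uses only Sections~\ref{secLog} to~\ref{secPolar}.

For $N\ge3$ one recovers Bourgain's theorem \cite{Bourgain}. The constant obtained in this way is not meant to compete with the recent bounds that are specific to harmonic measure \cite{ABG,Drop}.

\end{document}
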